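\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
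\newcommand{\g}{\mathfrak{g}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\rev}{\mathrm{rev}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A Jordan Theorem for Unitary Braided Categories and Local Subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to an error bounded in terms of $D$, all rigid $C^*$-tensor categories with a unitary braiding which are generated by an object of dimension at most $D$. No finiteness, non-degeneracy or simplicity is assumed. After removing a gauge group of bounded order, such a category is built, up to bounded index, from a pointed category and from Wess--Zumino--Witten categories at finite or infinite level. We give three applications. The statistical dimensions of superselection sectors lie in a closed well-ordered set $\Delta$ of order type $\omega^\omega$, whose set of accumulation points is exactly $2\Delta\cup3\Delta\cup\cdots$. For each $D$, every unitary modular category generated in dimension at most $D$ is a Chern--Simons category coupled by simple currents to one of finitely many exceptional categories. Local extensions are generated, up to bounded index, by simple currents and Longo--Rehren algebras.
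\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The index of an irreducible subfactor is quantized below $4$ \cite{Jon83}, and it is unrestricted from $4$ on \cite{Pop93}. The subfactors that occur in Quantum Field Theory are much more rigid, because locality equips the category of superselection sectors with a unitary braiding. In four spacetime dimensions the braiding is a symmetry. The category is then dual to a compact group by the theorem of Doplicher and Roberts \cite{DR89}, and all statistical dimensions are integers. In low dimensions the braiding need not be symmetric \cite{FRS89}. It is a long-standing problem to find what replaces the compact group in that case, see the survey \cite{Pin26}, and which statistical dimensions are possible.

Moore and Seiberg \cite{MS89a,MS89b} proposed that compact groups are the classical limits of rational theories, and that rational theories come from Chern--Simons theory with a compact gauge group. A current form of their conjecture asks whether Chern--Simons categories generate the unitary Witt group \cite{DMNO13,BCPT26}. Quantum groups have been recognized from prescribed fusion rules of classical type \cite{KW93,TW05} and from a generator of dimension less than $2$ \cite{FK93}. Gaps in the range of the dimension just above $2$ were found by Longo \cite{Lon92} and Rehren \cite{Reh95} for braided subfactors. For fusion categories, gaps were found with arithmetic methods by Calegari, Morrison and Snyder \cite{CMS11}, who also noted the limit points $2\sqrt2$ and $3$.

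A parallel problem concerns inclusions of theories. Bischoff, Del Vecchio and Giorgetti \cite{BDG21,BDG22} attach to an irreducible local discrete subfactor $\N\subset\M$ a compact hypergroup $K(\N\subset\M)$ of generalized gauge symmetries, and they prove a Galois correspondence for it. This leaves the question of which hypergroups, and which local subfactors, exist.

Our aim is to answer these questions in the sense in which Jordan's theorem \cite{Jor78} describes the finite subgroups of $\mathrm U(D)$, namely up to an index that depends only on $D$. We write $\W(\g,k)$ for the root lattice part of the Wess--Zumino--Witten category $\C(\g,k)$ of a semisimple Lie algebra $\g$. Each simple factor of $\g$ has its own level, which may be negative or infinite. We write $\C_\Gamma$ for a de-equivariantization and $\C/Z$ for a condensation of simple currents. See Section \ref{sec:prelim} for the definitions.

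\begin{thm}\label{thm:main}
For every $D\geq1$ there is a constant $J$ with the following property. Let $\C$ be a unitary braided category generated by an object of dimension at most $D$. Then the M\"uger center of $\C$ contains $\Rep(\Gamma)$, for a finite group $\Gamma$ of order at most $J$, such that:
\begin{itemize}
\item[$(i)$] There is an equivalence of braided tensor categories
$$(\C_\Gamma)_\ad\cong\big(\F\boxtimes\W(\g,k)\big)/Z.$$
Here $\F$ is a unitary braided fusion category with $\dim\F\leq J$, the Lie algebra $\g$ has a faithful representation of dimension at most $D$, and $Z$ is a group of transparent simple currents of order at most $J$.
\item[$(ii)$] The degrees of the invertible objects form a subgroup of index at most $J$ in the universal grading group of $\C_\Gamma$.
\end{itemize}
\end{thm}

By Ocneanu rigidity \cite{ENO05}, only finitely many $\F$ occur for each $D$. Neither a Lie algebra nor a root of unity appears in the hypothesis. Quantum groups arise here much as groups of Lie type arise in the theorem of Larsen and Pink \cite{LP11}. The proof is by compactness and it gives no explicit value of $J$.

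In Section \ref{sec:prelim}, we fix the notation and recall the facts that we need.

In Section \ref{sec:single}, we study one finitely generated category, with no uniformity in $D$. A gap for the monodromy, combined with amenability, isolates a compact Lie group (Theorem \ref{thm:single}).

In Section \ref{sec:recognition}, we show that a quantum group category close to the classical point can be recognized inside a unitary category from an amount of data that does not depend on the level (Theorem \ref{thm:recognition}).

In Section \ref{sec:limits}, we form limits of sequences of categories. We show that categories converging to $\Rep(G)$ contain the finite data just mentioned (Proposition \ref{prop:dequant}).

In Section \ref{sec:jordan}, we prove Theorem \ref{thm:main}.

In Section \ref{sec:appl}, we give the applications. We determine the order type and the accumulation points of the set of dimensions (Theorem \ref{thm:dim}). We prove the categorical Moore--Seiberg conjecture up to a finite list for each $D$ (Theorem \ref{thm:modular}). Finally, we describe local extensions and their hypergroups up to bounded index (Theorem \ref{thm:local} and Corollary \ref{cor:local}).

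\section{Preliminaries}\label{sec:prelim}

\subsection{Unitary braided categories}

We refer to \cite{LR97,EGNO15} for background. A \textbf{unitary braided category} is a strict rigid $C^*$-tensor category $\C$ with irreducible unit $\one$, direct sums, subobjects and a unitary braiding $\varepsilon$. We write $XY$ for $X\otimes Y$ and $Y\prec X$ for a subobject. The dimension is $d(X)$ and the normalized standard trace is $\tr$. Subcategories are full and closed under all these operations, and $\langle X\rangle$ is the one generated by $X$. A functor is \emph{dominant} if its image generates the target. We set $\dim\C=\sum_{Y\in\Irr\C}d(Y)^2$.

Let $M_{X,Y}=\varepsilon_{Y,X}\varepsilon_{X,Y}$ be the monodromy and let $S(X,Y)=\tr(M_{X,Y})$. Then
$$S(X,Y)=S(Y,X)=\overline{S(\bar X,Y)},\qquad |S(X,Y)|\leq1,$$
and $|S(X,Y)|=1$ if and only if $M_{X,Y}$ is a scalar. If $Y$ is irreducible, the normalized partial trace of $M_{X,Y}$ over $X$ is $S(X,Y)1_Y$, and $X\mapsto d(X)S(X,Y)$ is a character of the fusion ring.

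Two objects \emph{centralize} each other if $M_{X,Y}=1$. The \emph{transparent} objects are those that centralize every object. They form the M\"uger center $\C'$. The invertible objects generate $\C_\pt$, and the objects $Y\bar Y$ with $Y$ irreducible generate $\C_\ad$. These two subcategories centralize each other, and $\C_\ad$ is the trivial component of the universal grading. If irreducible objects $X_i$ generate $\C$, then the $X_i\bar X_i$ generate $\C_\ad$, and the degrees of the $X_i$ generate the universal grading group, which is abelian.

\begin{defi}
Let $\Delta\subset[1,\infty)$ be the set of dimensions of irreducible objects in all unitary braided categories.
\end{defi}

An object $X\cong\bar X$ defines a random walk on $\Irr\C$ with transition probabilities
$$\mathsf p(Y,W)=\frac{N_{YX}^W\,d(W)}{d(X)d(Y)},\qquad N_{YX}^W=\dim\Hom(W,YX).$$
Its law after $n$ steps from $\one$ is $\nu_n(Y)=\tr(z^n_Y)$, where $z^n_Y\in\End(X^n)$ is the isotypic projection. The amenability of unitary braided categories is due to Longo and Roberts \cite[Sec.~5]{LR97}. We include a short proof of the form that we use.

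\begin{lem}\label{lem:amen}
If $X\cong\bar X$, then $(\dim\Hom(\one,X^{2n}))^{1/2n}\to d(X)$. Equivalently, $\nu_{2n}(\one)^{1/2n}\to1$.
\end{lem}

\begin{proof}
Put $d=d(X)$. The limit is the norm of the symmetric matrix $N=(N_{YX}^W)$ on $\ell^2(\Irr\langle X\rangle)$, and it is at most $d$. Let $e\in\End(X^{n+1})$ be the Jones projection on the last two strands, so that $\tr(e)=d^{-2}$. Let $\sigma_i$ be the braid generators, and put $\beta_j=\sigma_j\cdots\sigma_{n-1}$ and $e_j=\beta_je\beta_j^*$ for $1\leq j\leq n$.

For $i<j$ we have $\beta_j^*\beta_i=b\sigma_{n-1}b'$, where $b,b'$ are braids on the first $n-1$ strands. The normalized partial trace of $\varepsilon_{X,X}$ is $d^{-1}$ times the twist, which is unitary. Hence $\tr(e_ie_j)=\|e\sigma_{n-1}e\|_2^2=d^{-4}$, and the elements $e_j-d^{-2}$ are mutually orthogonal. By averaging over $j$,
$$|\tr(z(e-d^{-2}))|\leq n^{-1/2}$$
for every contraction $z$ that commutes with $\End(X^n)\otimes1$. Take $z=\sum\pm(z^n_Y\otimes1)z^{n+1}_W$ with suitable signs. This gives
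$$\sum_{Y,W}\big|\nu_{n-1}(W)\mathsf p(W,Y)-\nu_n(Y)\mathsf p(Y,W)\big|\leq d^2n^{-1/2}.$$
So the sum of the geometric means of these two probability distributions tends to $1$. That sum is $d^{-1}\langle N\nu_n^{1/2},\nu_{n-1}^{1/2}\rangle$, and therefore $\|N\|=d$.
\end{proof}

\begin{lem}\label{lem:transparent}
A unitary braided functor $\Theta$ preserves dimensions and twists. If $\Theta$ is dominant, and $U$ and $Y\prec\Theta(U)$ are irreducible, then $Y$ is transparent if and only if $U$ is.
\end{lem}

\begin{proof}
We have $d(\Theta X)\leq d(X)$ by minimality of the dimension. The reverse inequality follows from Lemma \ref{lem:amen} for $X\oplus\bar X$, since $\Theta$ is faithful. Thus $\Theta$ preserves standard solutions and partial traces. In particular, $S(\Theta V,Y)=S(V,U)$ for every $V$.
\end{proof}

\subsection{De-equivariantization and condensation}

A subcategory of $\C'$ with trivial twist is of the form $\Rep(K)$ for a compact group $K$ \cite{DR89}. M\"uger \cite[Sec.~3, 4]{Mug00} constructs a unitary braided category $\C_K$, the \textbf{de-equivariantization}, with a dominant unitary braided functor $F:\C\to\C_K$. The group $K$ acts by tensor automorphisms of $\C_K$ that fix the objects $F(U)$. The action on morphism spaces is continuous, and
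\begin{equation}\label{eq:deeq}
\Hom_\C(RU,V)\cong\Hom_K\big(R,\Hom(FU,FV)\big),\qquad R\in\Rep(K).
\end{equation}
If $K$ is finite, $\C_K$ is the category of modules over the algebra of functions on $K$.

A group of \textbf{simple currents} is a finite group $Z$ of mutually centralizing invertible objects with trivial twist. We write $\C/Z$ for the de-equivariantization of the centralizer of $Z$ by $\langle Z\rangle$.

By an \emph{algebra} in a unitary braided fusion category we mean a connected \'etale algebra $A$, for instance the Q-system of an irreducible local subfactor. Its categories of modules and of local modules are $\C_A$ and $\C_A^0$. We use the following results of \cite[Sec.~3]{DMNO13} and \cite[Thm.~3.6, Prop.~3.7]{DNO13}.
\begin{itemize}
\item[(A1)] $\dim\C_A=\dim\C/d(A)$. If $\C$ is modular, then so is $\C^0_A$, its dimension is $\dim\C/d(A)^2$, and the Drinfeld center of $\C_A$ is $\C\boxtimes(\C_A^0)^\rev$.
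\item[(A2)] Let $A$ be an algebra in $\C_1\boxtimes\C_2$, and let $A_i=A\cap\C_i$ be its part in $\C_i$. As an algebra over $A_1\boxtimes A_2$, it is the Longo--Rehren algebra $\bigoplus_Y Y\boxtimes\overline{\phi(Y)}$ \cite{LR95} of a braid-reversing equivalence $\phi$ between subcategories of $(\C_1)^0_{A_1}$ and $(\C_2)^0_{A_2}$. If the $\C_i$ are modular and $A$ is Lagrangian, then $\phi$ is an equivalence of the whole categories.
\end{itemize}

\subsection{Quantum groups}\label{sec:qg}

Let $\g=\g_1\oplus\dots\oplus\g_r$ be a complex semisimple Lie algebra, possibly zero. Let $P$ and $Q$ be its weight and root lattices and $\rho$ its Weyl vector. Long roots have square length $2$.

For small $\hbar\in\CC^r$, consider Lusztig's quantum group with $q_\alpha=e^{\hbar_j(\alpha,\alpha)/4}$ for the roots $\alpha$ of $\g_j$. Its tilting modules modulo negligible morphisms form a semisimple ribbon category \cite{AP95,Saw06}. The irreducible objects are the Weyl modules $V_\lambda$, which are simple modules, with $\lambda$ dominant and in the \emph{alcove}
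$$\langle\lambda+\rho,\alpha^\vee\rangle<\ell_\alpha\quad\text{for all }\alpha>0.$$
Here $\ell_\alpha$ is the order of $q_\alpha^2$, and $\ell_\alpha=\infty$ if $\hbar_j=0$. The quantum dimension is
\begin{equation}\label{eq:qdim}
d_\hbar(\lambda)=\prod_j\ \prod_{\alpha>0\text{ in }\g_j}\frac{\sinh(\hbar_j(\lambda+\rho,\alpha)/2)}{\sinh(\hbar_j(\rho,\alpha)/2)}.
\end{equation}
A fixed tensor product of modules $V_\lambda$ is semisimple, with the classical multiplicities, once $\hbar$ is small enough. Let $\Q_\hbar$ be the subcategory spanned by the $V_\lambda$ with $\lambda\in Q$.

For levels $k_j\in(\ZZ\setminus\{0\})\cup\{\infty\}$, put $\hbar_j=\operatorname{sign}(k_j)\,2\pi i/(|k_j|+h_j^\vee)$. The resulting category is $\C(\g,k)$, and $\W(\g,k)$ is its root lattice part. Thus a negative level means the reversed braiding, and level $\infty$ means the representation category of the compact group. These categories are unitary \cite{Wen98}. If all levels are finite, $\C(\g,k)$ is modular and faithfully graded by $P/Q$. In that case the centralizer of $\W(\g,k)$ in $\C(\g,k)$ is pointed of dimension $|P/Q|$.

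\section{Finitely generated categories}\label{sec:single}

\begin{prop}\label{prop:nondeg}
Let $\D$ be a finitely generated unitary braided category in which $\one$ is the only irreducible transparent object with trivial twist. Let $I$ be its group of invertible objects. Then $I$ has finitely many orbits on $\Irr\D$, and $\D_\ad$ is a fusion category.
\end{prop}

\begin{proof}
By the hypothesis, there is at most one non-trivial irreducible transparent object $f$, and it is invertible with twist $-1$. If $Y$ is irreducible, then $fY$ and $Y$ have different twists, so $f\not\prec Y\bar Y$. Let $X\cong\bar X$ be a generator that contains $\one$. Let $X_i$ be its irreducible summands and put $d=d(X)$. The numbers $S(X,Y)=S(X,\bar Y)$ are real and at least $-1+2/d$.

We first show that there is $\kappa<1$ such that
\begin{equation}\label{eq:gap}
|S(X,Y)|\leq \kappa\quad\text{for every non-invertible irreducible }Y.
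\end{equation}
By Frobenius reciprocity, every non-zero projection in $\End(XY)$ has trace at least $d^{-2}$. Hence
$$\|M_{X,Y}-1\|^2\leq d^2\tr(|M_{X,Y}-1|^2)=2d^2(1-S(X,Y)).$$
The same holds for $\bar Y$. Thus $\|M_{X,W}-1\|^2\leq8d^2(1-S(X,Y))$ for every $W\prec Y\bar Y$.

The objects $\bar X_iX_i$ have finitely many irreducible summands. So if $S(X,Y)$ is close enough to $1$, every common irreducible summand of $\bar X_iX_i$ and $Y\bar Y$ is transparent, and hence trivial. Then $X_iY$ is irreducible and $M_{X_i,Y}$ is a scalar $\zeta_i$. It follows that $M_{X_i,\bar Y}=\bar\zeta_i$. Therefore $Y\bar Y$ is transparent, so $Y\bar Y\cong\one$. This proves \eqref{eq:gap}.

We now expand $S(X^{2n},X^{2m})$ in each of its arguments:
$$\nu_{2n}(\one)\leq\sum_Y\nu_{2n}(Y)S(X,Y)^{2m}=\sum_Y\nu_{2m}(Y)S(X,Y)^{2n}\leq\nu_{2m}(I)+\kappa^{2n}.$$
By Lemma \ref{lem:amen}, $\nu_{2n}(\one)>\kappa^{2n}$ for some $n$. Hence $\inf_m\nu_{2m}(I)>0$.

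The random walk descends to an irreducible Markov chain on $\Irr\D/I$, and we have just shown that this chain is positive recurrent. It is reversible for the weights $d(Y)^2/|I_Y|$, where $I_Y$ is the stabilizer of $Y$. So these weights are summable. Each is at least $1$, because every element of $I_Y$ occurs in $Y\bar Y$. Thus the number $R$ of orbits is finite.

Finally, let $g\in I\cap\D_\ad$. The scalars $M_{g,Y}$, $Y\in\Irr\D$, form a group. They depend only on the orbit of $Y$, so they are roots of unity of order at most $R$. They determine $g$ up to multiplication by $f$. Hence $I\cap\D_\ad$ is finite, and each orbit meets $\D_\ad$ in a finite set.
\end{proof}

\begin{thm}\label{thm:single}
Let $\cL$ be a finitely generated unitary braided category, and let $\Rep(K)$ be its subcategory of transparent objects with trivial twist. Then $K$ is a Lie group. If $K$ is connected and $G$ is its quotient by the center, then:
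\begin{itemize}
\item[$(1)$] $\cL_\ad=\F\boxtimes\Rep(G)$ for a fusion subcategory $\F$.
\item[$(2)$] For every irreducible $X$ we have $X\bar X\cong A\boxtimes(V\otimes\bar V)$, where $A\in\F$, $d(A)^{1/2}\in\Delta$, and $V$ is an irreducible representation of the Lie algebra of $G$.
\item[$(3)$] For every irreducible $X$ there are $n\geq1$ and $W\in\cL_\ad$ such that $X^nW$ contains an invertible object.
\end{itemize}
\end{thm}

\begin{proof}
Let $F:\cL\to\D=\cL_K$. By Lemma \ref{lem:transparent}, Proposition \ref{prop:nondeg} applies to $\D$.

\emph{$K$ is a Lie group.} Let $T$ be the image of a self-conjugate generator of $\cL$. Let $Y_1=\one,\dots,Y_R$ represent the orbits of $I$. Decompose each $TY_a$ into objects $Y_bg_i$, with $g_1,\dots,g_p\in I$. By iteration, $T^n$ is decomposed into objects $Y_bg_{i_1}\cdots g_{i_n}$. Such an object contains $\one$ only if $b=1$ and the product of the $g_i$ is trivial.

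The monoid of $(n_i)\in\ZZ_{\geq0}^p$ with $\prod g_i^{n_i}\cong\one$ is finitely generated. Choose a trivialization for each of its generators. Then all the spaces $\Hom(\one,T^n)$ are generated by the braiding and by finitely many morphisms between powers of $T$: the projections that define the $Y_a$ and $g_i$, the isometries of the decompositions, and the trivializations. An element of $K$ that fixes these morphisms acts trivially on every $\Hom(\one,T^n)$. It is then trivial by \eqref{eq:deeq}. So $K$ has a faithful finite-dimensional representation.

\emph{Splitting $X\bar X$.} Assume now that $K$ is connected, and let $X$ be irreducible. The group $K$ acts ergodically on $B_X=\End(FX)$ and it fixes the central projections. So $B_X=\End(V)$ and $FX\cong Y\otimes V$, where $Y$ is irreducible and $V$ is an irreducible projective representation of $K$.

The commutators of a lift of a central element with the lifts of elements of $K$ are scalars of determinant one. By connectedness they are trivial. Hence the center acts trivially on $B_X$, that is, $B_X\in\Rep(G)$. The objects $B_X$ with $X\in\Rep(K)$ already generate $\Rep(G)$.

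The average of $u\otimes\bar u$ over the unitary group of $B_X$ is a $K$-invariant projection in $\End(F(X\bar X))$. It defines a subalgebra $A_X\prec X\bar X$ with $F(A_X)\cong Y\bar Y$. The map
$$B_X\to\Hom(FA_X,F(X\bar X)),\qquad b\mapsto(b\otimes1)|_{FA_X},$$
is equivariant. By \eqref{eq:deeq} it gives a morphism $B_XA_X\to X\bar X$. This morphism is invertible, because its image under $F$ is.

\emph{The $A_X$ generate a fusion category.} By Ocneanu rigidity \cite[Thm.~2.31]{ENO05}, the fusion category $\D_\ad$ has finitely many tensor autoequivalences up to isomorphism. Since $K$ is divisible, each $k\in K$ acts on $\D_\ad$ by a functor that is isomorphic to the identity. Let $u$ be such a monoidal isomorphism. The multiplication of $FA_X$ is $K$-invariant, so $u_{FA_X}$ is an algebra automorphism.

The algebra $Y\bar Y$ is separable and $\Hom(\one,Y\bar Y)=\CC$. So it has no non-zero derivations, and its automorphism group is finite. Now $k$ acts on $\Hom(\one,F(A_{X_1}\cdots A_{X_n}))$ by $u_{FA_{X_1}}\otimes\dots\otimes u_{FA_{X_n}}$. Thus $K$ acts on this space through a finite group, and hence trivially.

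Let $\F$ be generated by the $A_X$. By \eqref{eq:deeq}, both $F:\F\to\D_\ad$ and $\F\boxtimes\Rep(K)\to\cL$ are fully faithful. This proves $(1)$ and $(2)$.

\emph{Proof of $(3)$.} The degrees of the elements of $I$ have finite index in the universal grading group of $\D$. So there are $n\geq1$ and $W\in\F$ such that $Y^nF(W)$ contains some $g\in I$. Hence $X^nW$ contains an irreducible $X'$ with $FX'\cong g\otimes\CC^m$. The antisymmetrizer in $\End(FX')^{\otimes m}$ is $K$-invariant. It defines an invertible subobject of $(X')^m\prec X^{nm}W^m$.
\end{proof}

\section{Recognition of quantum group categories}\label{sec:recognition}

Fix $\g\neq0$. We show that finitely many relations suffice to evaluate every closed diagram in $\Q_\hbar$, uniformly in $\hbar$. The argument combines the idea of the light ladders of Elias \cite{Eli15} with a reduction in the style of the diamond lemma \cite{Ber78}.

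\subsection{Words}

Let $\Lambda$ be the monoid of dominant weights in $Q$, and let $e=|P/Q|$. For $\lambda\in\Lambda$, let $|\lambda|$ be its height and let $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$. The support of $\lambda$ is $\{i:\lambda_i\neq0\}$. The \emph{letters} are the elements of
$$\Sigma=\{s\in\Lambda\setminus\{0\}: s_i\leq e\text{ for all }i\}.$$
This set is closed under conjugation. The weight of a word $w=s^1\cdots s^n$ is the sum of its letters, and $|w|$ is the height of that weight. We identify $w$ with the module $V_{s^1}\otimes\dots\otimes V_{s^n}$. Its \emph{top vector} is the product of the highest weight vectors.

For $\lambda\neq0$, let $h(\lambda)$ be the letter that has the same support as $\lambda$ and is congruent to $\lambda$ modulo $eP$. The \emph{normal word} of weight $\lambda$ is defined by $w_\lambda=h(\lambda)w_{\lambda-h(\lambda)}$ and $w_0=\emptyset$. A word is normal if and only if, for every pair $st$ of consecutive letters, $t$ lies in $eP$ and its support is contained in that of $s$.

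Order the letters totally so that those in $eP$ come first, in order of height. Order the words by height, then by length, then lexicographically from the right. This is a well-order, and $u<v$ implies $aub<avb$.

If $st$ is not normal, then $w_{s+t}<st$. Indeed, $w_{s+t}$ has at most two letters. If it has two, the second lies in $eP$, and it has smaller height than $t$ when $t\in eP$. Successive replacements $st\mapsto w_{s+t}$ therefore reduce every word of weight $\lambda$ to $w_\lambda$.

Choose $m\geq2$ larger than $|\langle\nu,\alpha_i^\vee\rangle|$ for all $i$ and all weights $\nu$ of the $V_s$, $s\in\Sigma$. Put $N=(m+1)\max_{s\in\Sigma}|s|$.

\begin{defi}
An \textbf{ascending step} is a morphism $1_a\otimes f\otimes1_b$, where $f:u\to v$, $u<v$ and $|v|\leq N$. A \textbf{descending step} is defined in the same way with $f:v\to u$. An ascending or descending \textbf{chain} is a composite of such steps, possibly empty.
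\end{defi}

From now on $\hbar$ is small, in a sense that depends only on $\g$. In particular, the words of height at most $2N$ decompose classically. By the replacements above, every word $w$ of weight $\lambda$ receives an ascending chain $w_\lambda\to w$ that preserves top vectors.

\begin{lem}\label{lem:valley}
Every morphism of $\Q_\hbar$ between words is a linear combination of composites $f\circ f'$, where $f'$ is a descending chain and $f$ is an ascending chain.
\end{lem}

\begin{proof}
For $\lambda\in\Lambda$ in the alcove, $w_\lambda$ is the direct sum of $V_\lambda$ and of tilting modules of lower highest weight. Let $i_\lambda:V_\lambda\to w_\lambda$ and $p_\lambda:w_\lambda\to V_\lambda$ be the maps that match the highest weight vector $v_\lambda$ with the top vector.

\emph{Step 1. Let $\lambda,\mu$ be in the alcove. Every $\phi:V_\mu\to V_s\otimes V_\lambda$ equals $(1\otimes p_\lambda)\,g\,i_\mu$, where $g:w_\mu\to sw_\lambda$ is a multiple of an ascending chain.}

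Let $\phi\neq0$ and $\nu=\mu-\lambda$. Let $x\otimes v_\lambda$ be the component of $\phi(v_\mu)$ in $V_s\otimes v_\lambda$, and call $x$ the leading term of $\phi$. It is the image of $v_\mu\otimes v_{-\lambda}$ under the associated map $V_\mu\otimes V_\lambda^*\to V_s$, where $v_{-\lambda}$ is the lowest weight vector. The vector $v_\mu\otimes v_{-\lambda}$ is cyclic and it is killed by $E_i^{\lambda_i+1}$. So $x$ determines $\phi$, and $x$ lies in
$$L(\lambda)=\{x\in V_s[\nu]:E_i^{\lambda_i+1}x=0\text{ for all }i\}.$$

Write $w_\lambda=w_{\lambda'}w_\eta$, where $w_{\lambda'}$ consists of the first $m$ letters, or of all of them if there are fewer. For each $i$, either $\eta_i=0$ or $\lambda_i'\geq m$. Hence $\mu'=\lambda'+\nu$ is dominant. Since $E_i^m=0$ on $V_s$, we also have $L(\lambda)=L(\lambda')$.

At $\hbar=0$, the dimension of $L(\lambda')$ is the multiplicity of $V_{\mu'}$ in $V_s\otimes V_{\lambda'}$ \cite[Thm.~2.1]{PRV67}. There are finitely many triples $(s,\lambda',\nu)$. So for small $\hbar$ the multiplicity is unchanged, while $\dim L(\lambda')$ cannot increase. Hence $x$ is the leading term of some $\phi':V_{\mu'}\to V_s\otimes V_{\lambda'}$.

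Put $g'=(1\otimes i_{\lambda'})\phi'p_{\mu'}:w_{\mu'}\to sw_{\lambda'}$. We have $w_{\mu'}\leq sw_{\lambda'}$ and $|sw_{\lambda'}|\leq N$. So $g'$ is an ascending step unless the two words coincide. If they coincide, replace $g'$ with the scalar by which it acts on the top vector. Let $\pi:w_\mu\to w_{\mu'}w_\eta$ be an ascending chain that preserves top vectors, and let $g=(g'\otimes1)\pi$. Then $(1\otimes p_\lambda)g\,i_\mu$ has leading term $x$, so it equals $\phi$.

\emph{Step 2. For every word $w$, the space $\Hom(V_\mu,w)$ is spanned by the $f\,i_\mu$ with $f$ an ascending chain.}

This is clear for the empty word. Assume it for $w$. By semisimplicity, $\Hom(V_\mu,sw)$ is the sum of the spaces $H_\lambda$ spanned by the $(1\otimes f\,i_\lambda)\phi$. Here $f:w_\lambda\to w$ is an ascending chain and $\phi$ is as in Step 1. With $g$ as in Step 1,
$$(1\otimes f)g\,i_\mu-(1\otimes f\,i_\lambda)\phi=\big(1\otimes f(1-i_\lambda p_\lambda)\big)g\,i_\mu\in\sum_{|\lambda''|<|\lambda|}H_{\lambda''}.$$
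Since $(1\otimes f)g$ is a multiple of an ascending chain, the claim for $sw$ follows by induction on $|\lambda|$.

\emph{Step 3.} Transposition with respect to the contravariant forms reverses arrows and preserves tensor products. So $\Hom(u,V_\mu)$ is spanned by the $p_\mu f'$ with $f'$ a descending chain. Therefore $\Hom(u,v)$ is spanned by the morphisms $f\,i_\mu p_\mu f'$. Each of these differs from $ff'$ by a morphism that factors through irreducibles of smaller height. Induction on $|\mu|$ concludes the proof.
\end{proof}

\subsection{Truncations}

\begin{defi}
Let $(X_s)_{s\in\Sigma}$ be objects of a braided tensor category, and interpret words as their tensor products. The \textbf{truncation} of $(X_s)$ consists of the spaces $\Hom(u,v)$ with $|u|,|v|\leq2N$, their composition, their tensor product whenever it stays in this range, and the braidings $\varepsilon_{X_s,X_t}$. An isomorphism of truncations is a family of linear bijections that preserves these data.
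\end{defi}

\begin{thm}\label{thm:recognition}
Let $\hbar$ be small, depending only on $\g$. Let $(X_s)$ be objects of a unitary braided category $\C$ whose truncation is isomorphic to that of $(V_s)$ in $\Q_\hbar$. Then $\Q_\hbar=\W(\g,k)$ for some levels $k$, and there is a braided tensor functor
$$\Psi:\W(\g,k)\to\C,\qquad\Psi(V_s)=X_s.$$
This functor is unitary for a suitable unitary structure on its source.
\end{thm}

\begin{proof}
Let $\U$ be the strict linear monoidal category whose objects are the words, presented by the morphisms and relations of the truncation. It is rigid, because the conjugate equations for a letter involve words of length at most three. There are monoidal functors $\U\to\Q_\hbar$ and $\U\to\C$. The first is full by Lemma \ref{lem:valley}. The image of the second is closed under adjoints.

\emph{We claim that $\End_\U(\emptyset)=\CC$.} For a morphism $u\to v$ of the truncation, the identity given by Lemma \ref{lem:valley} involves only words $\leq\max(u,v)$. So it holds in $\U$. Thus $\End_\U(\emptyset)$ is spanned by composites of ascending and descending steps.

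Consider a non-empty composite and an occurrence of its largest word $w$. It is reached by an ascending step and left by a descending step, and each of these acts on a subword of $w$. If the two subwords are disjoint, interchange the steps. This replaces $w$ by a smaller word. If they overlap, their union $w'$ has height at most $2N$. The two steps then compose to $1\otimes f\otimes1$, where $f:u\to v$ belongs to the truncation and $u,v<w'$. Expand $f$ by Lemma \ref{lem:valley}. All the new words are smaller than $w$. The claim follows by induction on the largest word and on the number of its occurrences.

\emph{The functor.} Suppose that $f\in\Hom_\U(\emptyset,w)$ vanishes in $\Q_\hbar$. By the claim, $gf=0$ for every $g\in\Hom_\U(w,\emptyset)$. Choose $g$ whose image in $\C$ is the adjoint of the image of $f$. By positivity, $f$ vanishes in $\C$. By rigidity, the same holds for all morphisms of $\U$.

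So $\U\to\C$ descends to the full subcategory of words in $\Q_\hbar$. It extends to $\Q_\hbar$, since $V_\lambda\prec w_\lambda$. The resulting functor $\Psi$ is braided, because it preserves the braidings of letters. It is faithful, like every tensor functor on a semisimple rigid category with irreducible unit. Pulling back the adjoint of $\C$ to the words makes $\Q_\hbar$ and $\Psi$ unitary.

\emph{The level.} This is a positivity argument of the kind introduced by Wenzl \cite{Wen88}. If $s$ is a letter of $\g_j$, then $e^{\hbar_j(s,s)}$ is an eigenvalue of the unitary $M_{X_s,X_s}$. So $\hbar$ is purely imaginary.

The square of the dimension of an irreducible object is determined by any solution of the duality equations. Hence $d(X_s)^2=d_\hbar(s)^2$, and $d(X_s)=d_\hbar(s)$ because $\hbar$ is small. The letters generate the fusion ring of $\Q_\hbar$. Therefore $d_\hbar(\lambda)=d(\Psi V_\lambda)>0$ for all $\lambda\in\Lambda$ in the alcove.

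Suppose that $\hbar_j=\pm2\pi i/\ell$, where $\ell>0$ is not an integer. Let $\rho_j$ and $\alpha_0$ be the Weyl vector and the highest root of $\g_j$. Since $\ell$ is large, there is $\lambda=2n\rho_j\in\Lambda$ with
$$(\lambda+\rho,\alpha)<\ell<(\lambda+\rho,\alpha_0)<2\ell$$
for all positive roots $\alpha\neq\alpha_0$ of $\g_j$. The number $\ell_\alpha(\alpha,\alpha)/2$ is infinite or a positive multiple of $\ell$. For $\alpha=\alpha_0$ it is infinite or an integer, so it is at least $2\ell$. Thus $\lambda$ lies in the alcove. But exactly one factor of \eqref{eq:qdim} is negative, which is a contradiction.
\end{proof}

\section{Classical limits}\label{sec:limits}

\subsection{Ultraproducts}

Let $\C_n$ be a sequence of unitary braided categories, and fix a free ultrafilter on the natural numbers. Limits are taken along the ultrafilter, and \emph{for most $n$} means on a set that belongs to it.

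We consider two categories whose objects are the sequences $X=(X_n)$ with $d(X_n)$ bounded. In $\C_\infty$, the morphisms are the bounded sequences modulo those that tend to zero. This is a unitary braided category with $d(X)=\lim d(X_n)$. In $\C_\KK$, the morphisms are all sequences modulo those that vanish for most $n$. This is a braided tensor category over the ultrapower $\KK$ of $\CC$, which is an algebraically closed field.

Recall that $\dim\Hom(X_n,Y_n)\leq d(X_n)d(Y_n)$. So for most $n$ this dimension equals the dimension of $\Hom(X,Y)$ in either category. The two categories are therefore semisimple, with the same irreducible objects and the same fusion rules. Any finite set of these fusion rules holds in $\C_n$ for most $n$.

\begin{lem}\label{lem:lift}
Let $\F\subset\C_\infty$ be a fusion subcategory. For most $n$, the components of its irreducible objects span a fusion subcategory $\F_n\subset\C_n$ with the same fusion rules and dimensions. If $Y$ centralizes $\F$, then $Y_n$ centralizes $\F_n$ for most $n$.
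\end{lem}

\begin{proof}
The first statement holds because the dimensions in a fusion category are Perron--Frobenius eigenvalues. For the second, we may assume that $Y$ is irreducible. The maps $U\mapsto d(U_n)S(U_n,Y_n)$ are characters of the fusion ring of $\F$, and they converge to $d$. This ring has finitely many characters, so they equal $d$ for most $n$.
\end{proof}

\subsection{Dequantization}

Let $\Phi(x,y)$ be the Knizhnik--Zamolodchikov associator. It is a series in two non-commuting variables which converges on pairs of small matrices of any fixed size.

Consider a symmetric monoidal category with associator $a$ and symmetry $\sigma$. An \emph{infinitesimal braiding} is a natural family $t_{X,Y}\in\End(XY)$ that commutes with $\sigma$ and satisfies $t_{X,YW}=t_{12}+t_{13}$. Drinfeld's formulas
\begin{equation}\label{eq:drinfeld}
a\circ\Phi(t_{12},t_{23}),\qquad\sigma\circ e^{t/2}
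\end{equation}
formally define a new associator and a braiding. We use two results of Drinfeld \cite{Dri90,Dri91}, see also \cite[Ch.~XIX]{Kas95} for the first and \cite[Sec.~3]{BN98} for the second.
\begin{itemize}
\item[(D1)] Let $\Omega_j$ be the Casimir tensor of $\g_j$. The structure \eqref{eq:drinfeld} on $\Rep(\g)$ with $t=\sum_j\hbar_j\Omega_j$ is equivalent over $\CC[[\hbar]]$ to the braided category of modules of the quantum group. The equivalence preserves highest weights.
\item[(D2)] The formulas \eqref{eq:drinfeld} define an isomorphism from the completed category of parenthesized braids onto the completed category of parenthesized chord diagrams. It is compatible with doubling, adding and removing strands.
\end{itemize}

The inverse of the isomorphism in (D2) can be written as follows. The substitution $(x,y)\mapsto(x,\Phi(x,y)^{-1}y\Phi(x,y))$ is tangent to the identity. So there is a unique series $\Xi$ with $\Xi(x,\Phi^{-1}y\Phi)=\Phi(x,y)$. By the inverse function theorem, $\Xi$ also converges on small matrices of any fixed size. In a strict braided category, put
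\begin{equation}\label{eq:inverse}
t_{X,Y}=\log M_{X,Y},\qquad\sigma=\varepsilon\,e^{-t/2},\qquad a_{X,Y,W}=\Xi(t_{X,Y}\otimes1,1\otimes t_{Y,W})^{-1}.
\end{equation}
Consider the assertion that $(a,\sigma)$ is a symmetric monoidal structure, that $t$ is an infinitesimal braiding for it, and that \eqref{eq:drinfeld} returns $(1,\varepsilon)$. This amounts to finitely many identities between expressions in the pure braid group $P_4$. By (D2), they hold in $\CC[P_4]$ modulo every power of the augmentation ideal.

\begin{lem}\label{lem:krull}
For each $p$, these identities hold in all representations $P_4\to\mathrm{GL}_p(\CC)$ that are close enough to the trivial one.
\end{lem}

\begin{proof}
Let $(\mathcal O,\mathfrak m)$ be the local ring of the analytic space $\Hom(P_4,\mathrm{GL}_p(\CC))$ at the trivial representation. The difference of the two sides of an identity is a matrix with entries in $\mathcal O$. The tautological representation over $\mathcal O/\mathfrak m^j$ kills the $j$-th power of the augmentation ideal. So the entries lie in $\bigcap_j\mathfrak m^j$, which is zero by Krull's theorem.
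\end{proof}

\begin{prop}\label{prop:dequant}
Let $G$ be a compact connected Lie group with trivial center and complexified Lie algebra $\g$. Suppose that $\Rep(G)$ is a braided subcategory of $\C_\infty$, with irreducible objects $V_\lambda=(V_{\lambda,n})$. Then there are $\hbar_n\to0$ such that, for most $n$, the truncation of $(V_{s,n})_{s\in\Sigma}$ in $\C_n$ is isomorphic to that of $(V_s)$ in $\Q_{\hbar_n}$.
\end{prop}

\begin{proof}
Let $\mathcal R\subset\C_\KK$ be the subcategory spanned by the $V_\lambda$. Take four objects of $\mathcal R$. The group $P_4$ acts by left multiplication on the endomorphism algebra of the product of their $n$-th components. These representations have a fixed dimension for most $n$. They tend to the trivial representation, because $\Rep(G)$ is symmetric.

By Lemma \ref{lem:krull}, the formulas \eqref{eq:inverse}, applied for each $n$, define a symmetric monoidal structure $(a,\sigma)$ on $\mathcal R$ with an infinitesimal braiding $t$. Naturality holds because an intertwiner of matrices intertwines convergent series in them.

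Since $a\to1$, the old duality morphisms have invertible zigzag composites in the new structure. So $(\mathcal R,a,\sigma)$ is rigid. If $j>d(V)$, the antisymmetrizer on $V^j$ is a sequence of idempotents that tends to zero, so it vanishes. A finitely generated symmetric tensor category over $\KK$ with this property is the representation category of a linear algebraic group $G'$, by Deligne's theorem \cite[Thm.~7.1, Cor.~6.20]{Del90}.

The group $G'$ is reductive and connected, because $\mathcal R$ is semisimple and has no non-trivial fusion subcategory. An isomorphism between the representation semirings of two connected reductive groups is induced by an isomorphism of the groups \cite[Thm.~1.2]{KLV14}. Thus $(\mathcal R,a,\sigma)\cong\Rep(G)\otimes\KK$, compatibly with the labels $\lambda$.

Under this equivalence, $t$ becomes a bilinear form on the coordinate ring of $G'$ which is a point derivation at the identity in each variable. So $t\in\g\otimes\g\otimes\KK$. It is invariant, hence $t=\sum_j\hbar_j\Omega_j$ with $\hbar=(\hbar_n)\in\KK^r$. For a letter $s$ of $\g_j$, the number $\hbar_j(s,s)$ is an eigenvalue of $t_{V_s,V_s}$. Therefore $\hbar_n\to0$.

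On bracketed words of height at most $2N$, the equivalence is a solution of finitely many polynomial equations. For most $n$ it thus gives complex linear bijections between morphism spaces. These preserve composition and tensor products, and they carry $a$, $\sigma$, $t$ to the trivial associator, the flip and $\sum_j\hbar_{j,n}\Omega_j$. They then also match the convergent series \eqref{eq:drinfeld}. So the truncation of $(V_{s,n})$ is isomorphic to that of the Knizhnik--Zamolodchikov category with parameter $\hbar_n$.

It remains to compare the latter with $\Q_\hbar$. Both truncations have structure constants that are holomorphic near $\hbar=0$. An isomorphism, together with its inverse, is a solution of a finite system of polynomial equations with such coefficients. By (D1), the system has a solution in $\CC[[\hbar]]$. By Artin's approximation theorem \cite{Art68}, it has a convergent solution. Hence the two truncations are isomorphic for all small $\hbar$.
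\end{proof}

\section{The Jordan theorem}\label{sec:jordan}

The functor of Theorem \ref{thm:recognition} need not be full. The next lemma shows that only simple currents can be responsible for this.

\begin{lem}\label{lem:kernel}
For each $\g$ there is a finite set $\Lambda_0\subset\Lambda$ with the following property. Let $\F$ be a unitary braided fusion category and let $\Theta:\F\boxtimes\W(\g,k)\to\A$ be a dominant unitary braided functor. Assume that $\Theta$ is fully faithful on $\F$, and that it maps the $V_\lambda$, $\lambda\in\Lambda_0$, to inequivalent irreducible objects. Then $\A\cong(\F\boxtimes\W(\g,k))/Z$ for a group $Z$ of transparent simple currents with $|Z|\leq|P/Q|$.
\end{lem}

\begin{proof}
Let $G_j$ be the compact adjoint group of $\g_j$. By Jordan's theorem, the irreducible representations of the finite subgroups of $G_j$ have bounded dimension. Let $\Lambda_0$ consist, for each $j$, of the adjoint representation and of one irreducible representation of $G_j$ whose dimension exceeds this bound.

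Put $\B=\F\boxtimes\W(\g,k)$. The Doplicher--Roberts group of $\B'$ is $K_1\times G_\infty\times C$. Here $K_1$ is the finite group of $\F'$, and $G_\infty$ is the product of the $G_j$ with $k_j=\infty$. The group $C$ comes from the finite levels, and it is abelian of order at most $|P/Q|$.

By Lemma \ref{lem:transparent}, $\Theta$ maps $\B'$ to $\A'$. By the uniqueness of the (super) fiber functor, there is a closed subgroup $H\subset K_1\times G_\infty\times C$ with
$$\Hom(\Theta U,\Theta V)=\Hom_H(U,V),\qquad U,V\in\B'.$$
The complexified Lie algebra of $H$ is $H$-invariant. By the hypothesis, it is a sum of some of the $\g_j$. Suppose that it omits some $\g_j$ with $k_j=\infty$. Then $H$ has finite image in $G_j$, contrary to the choice of $\Lambda_0$. So $G_\infty\subset H$.

Moreover, $H$ projects onto $K_1$, since $\Theta$ is full on $\F'$. Hence $HC$ is the whole group. As $C$ is central, $H$ is normal, and the quotient by $H$ is a quotient of $C$. Let $Z$ be the group of characters of that quotient. Its elements are mapped to $\one$, so they are transparent simple currents.

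An irreducible $U$ with $\one\prec\Theta U$ is transparent by Lemma \ref{lem:transparent}. Hence it belongs to $Z$. Thus
$$\dim\Hom(\one,\Theta U)=\sum_{z\in Z}\dim\Hom(z,U),\qquad U\in\B.$$
So the functor $\B/Z\to\A$ induced by $\Theta$ is fully faithful. Being dominant, it is an equivalence.
\end{proof}

\begin{prop}\label{prop:sequence}
Let $\C_n$ be generated by $X_n$, with $d(X_n)\leq D$. Then there is a constant $J$ such that the conclusion of Theorem \ref{thm:main} holds for most $\C_n$, with groups $\Gamma_n$, a fixed Lie algebra $\g$ and parameters $\hbar_n\to0$.

Moreover, let $Y_n$ be irreducible summands of the images of $X_n$ in $(\C_n)_{\Gamma_n}$. Then there are $\delta\in\Delta$ and a dominant weight $\lambda$ such that $d(Y_n)=\delta\,d_{\hbar_n}(\lambda)$ for most $n$.
\end{prop}

\begin{proof}
Let $\cL\subset\C_\infty$ be generated by $(X_n)$, and let $K$ be its group as in Theorem \ref{thm:single}. Then $\Gamma=K/K^0$ is finite.

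By Lemma \ref{lem:lift}, $\Rep(\Gamma)\subset\cL'$ lifts to transparent fusion subcategories of $\C_n$. Their twists are signs that converge to $1$. So for most $n$ they are of the form $\Rep(\Gamma_n)$, with $|\Gamma_n|=|\Gamma|$. The function algebras of the $\Gamma_n$ define an algebra of dimension $|\Gamma|$ in $\Rep(\Gamma)$, which must be the function algebra of $\Gamma$.

Hence, if we replace $\C_n$ by $(\C_n)_{\Gamma_n}$ and $X_n$ by its image, then $\cL$ is replaced by $\cL_\Gamma$. By Lemma \ref{lem:transparent}, $K$ is replaced by $K^0$. We may thus assume that $K$ is connected.

By Theorem \ref{thm:single}, $\cL_\ad=\F\boxtimes\Rep(G)$. Each irreducible summand $Y^i$ of $(X_n)$ satisfies
\begin{equation}\label{eq:split}
Y^i\bar Y^i\cong A_i\boxtimes(V_{\lambda^i}\otimes\bar V_{\lambda^i}).
\end{equation}
These objects generate $\cL_\ad$. So $\bigoplus_iV_{\lambda^i}$ is a faithful representation of $\g$, and its dimension is at most $D$.

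For most $n$, Proposition \ref{prop:dequant} and Theorem \ref{thm:recognition} give levels $k_n$ and unitary braided functors $\Psi_n:\W(\g,k_n)\to\C_n$ with $\Psi_n(V_s)=V_{s,n}$. If $\g=0$, there is nothing to construct. For each fixed $\lambda\in\Lambda$ we have $\Psi_n(V_\lambda)\cong V_{\lambda,n}$ for most $n$. This follows by induction on $|\lambda|$, since $w_\lambda$ decomposes with the classical multiplicities on both sides.

By Lemma \ref{lem:lift}, $\F$ lifts to $\F_n\subset\C_n$, and $\F_n$ centralizes the finitely many $V_{s,n}$. We obtain unitary braided functors
$$\Theta_n:\F_n\boxtimes\W(\g,k_n)\to\C_n.$$
For most $n$, the category $\F_n$ and the objects $V_{s,n}$ lie in $(\C_n)_\ad$. By \eqref{eq:split}, the generators $Y^i_n\bar Y^i_n$ of $(\C_n)_\ad$ lie in the image of $\Theta_n$. So $\Theta_n$ is a dominant functor onto $(\C_n)_\ad$. Lemma \ref{lem:kernel} applies for most $n$, and it gives $(i)$.

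By Theorem \ref{thm:single}$(3)$, there is $p\geq1$ such that, for most $n$, the $p$-th multiple of the degree of each $Y^i_n$ is the degree of an invertible object. The index in $(ii)$ is then at most $p^D$.

The last statement follows by taking dimensions in the $n$-th component of \eqref{eq:split}, with $\delta=d(A_i)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the theorem fails for some $D$. For each $n$, choose a category $\C_n$ for which the conclusion fails with $J=n$. This sequence contradicts Proposition \ref{prop:sequence}.
\end{proof}

\begin{rmk}
For $\C=\Rep(H)$ with $H\subset\mathrm U(D)$ finite, the theorem says that $H$ has a normal subgroup of bounded index whose center has bounded index. This is Jordan's theorem, which we used in Lemma \ref{lem:kernel}. The dihedral groups show that $\Gamma$ is needed. The group $Z$ appears in the even parts of the $D_{2n}$ subfactors.
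\end{rmk}

\section{Applications}\label{sec:appl}

In this section, \emph{bounded} means bounded in terms of $D$.

\subsection{The range of the statistical dimension}

\begin{thm}\label{thm:dim}
\begin{itemize}
\item[$(1)$] The set $\Delta$ is closed and well-ordered.
\item[$(2)$] Its set of accumulation points is $\bigcup_{m\geq2}m\Delta$, where $m$ runs over the integers. Its order type is $\omega^\omega$.
\item[$(3)$] For every $D$ there is a finite set $\Delta_D\subset\Delta$ with the following property. Every element of $\Delta\cap[1,D]$ is the product of an element of $\Delta_D$ and of the dimension of an irreducible object $V_\lambda$ of some $\C(\g,k)$, where $V_\lambda$ has classical dimension at most $D$.
\end{itemize}
\end{thm}

\begin{proof}
The set $\Delta$ is closed under products and it contains the positive integers. Let $X_n$ be irreducible objects of bounded dimension, and apply Proposition \ref{prop:sequence} to $\langle X_n\rangle$. The group $\Gamma_n$ permutes transitively the classes of the irreducible summands of the image of $X_n$. So these summands have equal dimensions, and their number is constant for most $n$. Hence there are $\delta\in\Delta$ and $\lambda$ such that
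\begin{equation}\label{eq:dimformula}
d(X_n)=\delta\,d_{\hbar_n}(\lambda)\leq\delta\,d_0(\lambda)=\lim d(X_n)\quad\text{for most }n.
\end{equation}
The inequality holds because $d_{\hbar_n}(\lambda)$ is a value of the character of $V_\lambda$ on the compact torus. By \eqref{eq:dimformula}, the limit belongs to $\Delta$, and the sequence $d(X_n)$ is not strictly decreasing. This proves $(1)$.

If the $d(X_n)$ are pairwise distinct, then $\lambda\neq0$. So the limit lies in $m\Delta$ with $m=d_0(\lambda)\geq2$. Conversely, $m\delta$ is the limit of the numbers $\delta\sin(m\pi/\ell)/\sin(\pi/\ell)$ as $\ell\to\infty$. These belong to $\Delta$, as one sees by taking a product with $\C(\mathfrak{sl}_2,\ell-2)$.

The union $\bigcup m\Delta$ is locally finite. So the $j$-th derived set of $\Delta$ is the union of the sets $m_1\cdots m_j\Delta$ with all $m_i\geq2$. Its least element is $2^j$, which therefore has position $\omega^j$ in $\Delta$ for $j\geq1$. This proves $(2)$.

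By $(1)$, $\Delta$ is countable. If $(3)$ fails, enumerate $\Delta$, and choose $X_n$ whose dimension violates $(3)$ for the set of the first $n$ elements. This contradicts \eqref{eq:dimformula}.
\end{proof}

For example, the first accumulation points of $\Delta$ are $2$, $2\sqrt2$, $3$, $1+\sqrt5$ and $2\sqrt3$.

\begin{cor}
The indices of the irreducible braided subfactors of finite index form a well-ordered set. So do the finite statistical dimensions of the irreducible sectors of all conformal nets. So do the hyperdimensions of the irreducible representations of all the hypergroups $K(\N\subset\M)$ of irreducible local discrete type $\mathrm{III}$ subfactors.
\end{cor}

\begin{proof}
The index is the dimension of the dual canonical endomorphism, so it is a finite sum of elements of $\Delta$. The finite sums of elements of a well-ordered subset of $[1,\infty)$ form a well-ordered set. Statistical dimensions belong to $\Delta$, and so do hyperdimensions by \cite[Thm.~6.5]{BDG21}.
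\end{proof}

\subsection{Modular categories}

\begin{thm}\label{thm:modular}
For every $D$ there is a finite list of unitary modular categories with the following property. Every unitary modular category $\C$ generated by an object of dimension at most $D$ is of the form
$$\C\cong\big(\E\boxtimes\C(\g,k)\boxtimes\T\big)/Z.$$
Here $\E$ is in the list, the levels are finite, $\T$ is pointed and modular, $Z$ is a group of simple currents, and $\dim\g$ and $|Z|$ are bounded.

In particular, these categories fall into finitely many Witt classes modulo the subgroup generated by the $\C(\g,k)$ and the pointed categories.
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:main}. The group $\Gamma$ is trivial, and the levels are finite. Let $(I,q)$ be the group of invertible objects with its twist, and let $b$ be the associated bicharacter. By modularity, $\C_\ad$ is the centralizer of $I$ and $\dim\C=|I|\dim\C_\ad$. The radical of $b$ lies in the M\"uger center of $\C_\ad$. By Lemma \ref{lem:transparent}, its order is bounded.

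\emph{A subgroup $I_1\subset I$ of index at most $2$ embeds with bounded index in a non-degenerate quadratic group.} Let $x\neq0$ be in the radical, which has order $r$, and let $\chi$ be a character of $I$ with $\chi(x)\neq1$. Then $\chi^r=b(y,\cdot)$ for some $y\in I$. Choose $\zeta$ with $\zeta^{2r}=\chi(y)$.

The quadratic form $(u,n)\mapsto q(u)\chi(u)^n\zeta^{n^2}$ on $I\oplus\ZZ$ has $(-y,r)$ in its radical. So it descends to the quotient by $(-2y,2r)$. This quotient contains $I$ with index $2r$, and $x$ is not in its radical.

After boundedly many such steps we get $I'\supset I$, of bounded index, whose radical meets $I$ trivially. Divide $I'$ by the kernel of $q$ on its radical. The radical that remains has order at most $2$. If it is generated by $f\neq0$, then $f$ is not of the form $2u$, since that would give $-1=q(f)=b(u,f)=1$. So the radical splits off, and the claim follows.

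\emph{The coset category.} Let $\T$ be the pointed modular category so obtained. Put
$$\V=\W(\g,k)\boxtimes\langle I_1\rangle\ \subset\ \tilde\V=\C(\g,k)\boxtimes\T.$$
The centralizer of $\V$ in $\tilde\V$ is pointed, and its dimension $p=\dim\tilde\V/\dim\V$ is bounded. There is a braided functor $\Psi:\V\to\C$, which we may take to be unitary \cite{Reu23}.

The image $L=\bigoplus_{V\in\Irr\V}\Psi(V)\boxtimes\bar V$ of the Longo--Rehren algebra is a commutative Q-system in $\C\boxtimes\tilde\V^\rev$. Its part in $\C$ is $\one$, so it is connected. Let $\E$ be its category of local modules. By (A1),
$$\dim\E=\frac{p\dim\C}{\dim\V}\leq2p\dim\F.$$
By Ocneanu rigidity, there are finitely many possibilities for $\E$.

\emph{Recovering $\C$.} By (A1), $\C\boxtimes(\tilde\V\boxtimes\E)^\rev$ is the Drinfeld center of the category of $L$-modules. Its canonical Lagrangian algebra contains $U\boxtimes V\boxtimes\bar E$ with multiplicity $\dim\Hom(U\boxtimes V,E)$, for $E\in\Irr\E$. The part of this algebra in $\C$ is trivial. So by (A2), $\C\cong(\tilde\V\boxtimes\E)^0_A$, where $A$ is the part in the other factor. Comparing dimensions gives $d(A)=p$.

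For each of the $p$ invertible objects $z$ that centralize $\V$, the free module $E_z$ on $\one\boxtimes z$ is local and invertible, and $z\boxtimes\bar E_z\prec A$. These objects exhaust $A$. So $A$ is the algebra of a group of simple currents of order $p$.
\end{proof}

\subsection{Local subfactors}

Here, and only here, we use the theorem of Gannon \cite{Gan23}, which builds on work of Ocneanu and Schopieray \cite{Sch18}: for a simple Lie algebra $\g$ and all but finitely many levels $k$, every algebra in $\C(\g,k)$ is a sum of invertible objects.

Let $\C$ be a unitary braided fusion category generated by an object of dimension at most $D$. Let $\Gamma$, $\g$ and $k$ be as in Theorem \ref{thm:main}. Write $\W_i=\W(\g_i,k_i)$, and let $\W_I$ be the product of the $\W_i$ over a set $I$ of indices. The \emph{pullback} $B_I$ of an algebra $A\in\C_\Gamma$ is its image under the right adjoint of $\W_I\to\C_\Gamma$. It is an algebra in $\W_I$, and its image in $\C_\Gamma$ maps to $A$.

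\begin{thm}\label{thm:local}
For every algebra $A$ in $\C_\Gamma$ there is a set of disjoint pairs $\{i,j\}$ of indices such that:
\begin{itemize}
\item[$(1)$] For each pair, $B_{\{i,j\}}$ is the Longo--Rehren algebra of a braid-reversing equivalence $\W_i/Z_i\to\W_j/Z_j$, where $Z_i$ and $Z_j$ are groups of simple currents.
\item[$(2)$] Let $A^\circ\subset A$ be the subalgebra generated by the invertible summands of $A$ and by the images of these $B_{\{i,j\}}$. Then $d(A)/d(A^\circ)$ is bounded.
\end{itemize}
\end{thm}

\begin{proof}
We write $\C$ for $\C_\Gamma$. We discard the indices whose level is below a threshold depending on $D$. Their contribution to $\dim\C$ is bounded.

Let $X_i\in\W_i$ be the adjoint representation. We choose the threshold so that Gannon's theorem applies, and so that the following classical facts hold in each remaining $\W_i$. First, $X_i\prec X_iX_i$. Second, every non-trivial irreducible $V\prec X_iX_i$ is non-invertible and generates $\W_i$, and $V\bar V$ contains no non-trivial invertible object.

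Let $\A=\C_A$, and let $\A_I\cong(\W_I)_{B_I}$ be the subcategory generated by the image of $\W_I$. Call $I$ \emph{free} if $B_I$ is a sum of invertible objects. Singletons are free by Gannon's theorem. The invertible objects of $\W_I$ are transparent, since $(\W_I)_\ad=\W_I$. So if $I$ is free, $\A_I$ is a braided category of the form $\W_I/Z$.

\emph{Step 1. Let $I$ be free and $Y\in\Irr\A_I$. Either $Y$ is transparent and invertible, or $\langle Y\rangle\supset\A_i$ for some $i\in I$.}

The irreducible summands of $X_iX_i$ remain irreducible in $\A_I$. If a non-trivial one occurs in $Y\bar Y$, then $\A_i\subset\langle Y\rangle$. Otherwise each $X_iY$ is irreducible, so $M_{X_i,Y}$ is a scalar. This scalar is $1$ because $X_i\prec X_iX_i$. So $Y$ is transparent. By Lemma \ref{lem:transparent}, it comes from the M\"uger center of $\W_I$, which is pointed.

In particular, the invertible objects of $\A_I$ are transparent, and there are at most $|P/Q|$ of them.

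\emph{Step 2. If the $\A_i$, $i\in I$, are pairwise distinct, then $I$ is free.}

Suppose that $I$ is free and that $\A_j\neq\A_i$ for all $i\in I$. Let $U\boxtimes V\prec B_{I\cup\{j\}}$ be irreducible. The images of $\bar U$ and $V$ have a common irreducible summand $Y\in\A_I\cap\A_j$.

If $Y$ is not invertible, Step 1 gives $\A_i\subset\A_j$ for some $i\in I$. Step 1 for $\{j\}$ then gives $\A_i=\A_j$, a contradiction. So $Y$ is invertible, and hence transparent both in $\A_I$ and in $\A_j$. By Lemma \ref{lem:transparent}, $U$ and $V$ are transparent, so they are invertible.

\emph{Step 3. The pairs.} Suppose that $\A_i=\A_j$ with $i\neq j$. The images of $\W_i$ and $\W_j$ in the Drinfeld center of $\A$ centralize each other. So the two braidings on $\A_i=\A_j$ are reverse to each other. Neither is symmetric, so no three of the $\A_i$ coincide. We take as pairs the $\{i,j\}$ with $\A_i=\A_j$.

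For such a pair, write $\A_i=\W_i/Z_i$ and $\A_j=\W_j/Z_j$. Since $\A_{\{i,j\}}=\A_i$, (A1) gives $d(B_{\{i,j\}})=|Z_i||Z_j|\dim\A_i$. So the two subcategories in (A2) are the whole categories. This proves $(1)$.

\emph{Step 4. The index.} Let $\C_0\subset\C$ be generated by $\C_\pt$ and by the images of the remaining $\W_i$. By Theorem \ref{thm:main}, $\dim\C/\dim\C_0$ is bounded. The image of $\C_0$ in $\A$ has dimension $\dim\C_0/d(A\cap\C_0)$. By (A1), it has bounded index in $\A$.

Let $I$ contain one index from each pair and all the unpaired indices. The image of $\C_0$ is generated by $\A_I$ and by the image of $\C_\pt$. By Steps 1 and 2, these two subcategories have bounded intersection, and $d(B_I)$ is bounded. Hence, up to bounded factors in both directions,
$$\frac{\dim\C}{d(A)}\ \asymp\ \frac{\dim\C_\pt}{d(A\cap\C_\pt)}\ \prod_{i\in I}\dim\W_i.$$
The algebra $A^\circ$ has the same invertible summands and the same pairs as $A$. Applying the estimate to both algebras proves $(2)$.
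\end{proof}

An algebra in $\C$ itself is contained, with index at most $|\Gamma|$, in one to which the theorem applies. Namely, take a connected summand of its image in $\C_\Gamma$. If $\C$ is modular, then $\Gamma$ is trivial and no such step is needed.

\begin{cor}\label{cor:local}
For every $D$ there is a constant $J$ with the following property. Let $\N\subset\M$ be an irreducible local type $\mathrm{III}$ subfactor whose Q-system lies in a unitary modular category generated by an object of dimension at most $D$. Let $\mathcal P$ be the intermediate factor generated by $\N$, by the charged fields of dimension one, and by the Longo--Rehren algebras of Theorem \ref{thm:local}. Then $[\M:\mathcal P]\leq J$. The subhypergroup of $K(\N\subset\M)$ that fixes $\mathcal P$ pointwise has at most $J$ elements.
\end{cor}

\begin{proof}
The factor $\mathcal P$ corresponds to $A^\circ$, so $[\M:\mathcal P]=d(A)/d(A^\circ)$. By the Galois correspondence \cite[Thm.~5.2]{BDG22}, the subhypergroup in question is $K(\mathcal P\subset\M)$. Let $\gamma$ be the canonical endomorphism of $\mathcal P\subset\M$. The functions on $K(\mathcal P\subset\M)$ form the commutative algebra $\Hom(\gamma,\gamma)$ \cite[Sec.~2.5]{BDG22}. The dimension of this algebra is at most $d(\gamma)=[\M:\mathcal P]$.
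\end{proof}

\end{document}
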